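\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newenvironment{proof}{\noindent\emph{Proof} ---}{\nolinebreak\hfill$\blacksquare$\medbreak}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title{Smooth first integrals and the classification of integrable non linear Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
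We determine which equations $\partial_t^2u-\Delta u+V'(u)=0$ on flat tori have first integrals beyond the energy and the momentum. The potential is an arbitrary real analytic function with a non degenerate minimum, and the first integrals need be neither local nor analytic. Apart from the linear equation and, in one space dimension, the sine-Gordon, sinh-Gordon and Tzitz\'eica equations, the following holds for all but countably many sizes of the torus: every smooth first integral defined near the equilibrium agrees there to infinite order with a function of the energy and the momentum, and every analytic one is such a function. So is every time dependent analytic first integral which stays bounded on a fixed complex ball.
\end{abstract}

On a flat torus $\T_L=\R^n/L\Gamma$, where $\Gamma$ is a lattice and $L>0$, the linear Klein--Gordon equation is a collection of uncoupled oscillators, and the energy of each of them is conserved. For the non linear equation
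\begin{equation}\label{kg}
\frac{\partial^2u}{\partial t^2}-\Delta u+V'(u)=0
\end{equation}
Noether's theorem provides only the energy and the momentum,
\[
H=\int_{\T_L}\Big(\frac12(\partial_tu)^2+\frac12|\vec\nabla u|^2+V(u)\Big)d\vec x,\qquad
P=\int_{\T_L}\partial_tu\,\vec\nabla u\,d\vec x .
\]
In particular the linear first integrals of the free field, which become the creation and annihilation operators after quantization, are lost. Harrivel and H\'elein \cite{HH,H} recovered them in the form of convergent series $\cF_t$ indexed by trees. However these series depend explicitly on time, and the ball on which they are shown to converge shrinks as $t$ grows. On $\R^n$ dispersion sometimes allows one to reach $t=\infty$, and scattering theory then yields a complete set of first integrals \cite{BZ}. We ask here which first integrals exist on a torus, where this mechanism is absent.

Throughout the paper $V$ is real analytic near $0$, with $V(0)=V'(0)=0$ and $V''(0)>0$. After a dilation of space-time we may assume $V''(0)=1$. We call $V$ \emph{exceptional} if $V'(u)=u$, or if $n=1$ and, for some real $\beta\neq0$,
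\begin{equation}\label{list}
V'(u)=\frac{\sin\beta u}{\beta},\qquad V'(u)=\frac{\sinh\beta u}{\beta}\qquad\hbox{or}\qquad V'(u)=\frac{e^{2\beta u}-e^{-\beta u}}{3\beta}.
\end{equation}
These are the sine-Gordon, sinh-Gordon and Tzitz\'eica equations. For $s>n/2$ the Cauchy data $[u]_t=(u,\partial_tu)|_t$ of small solutions depend analytically on $[u]_0$ in $\mathcal H^s:=H^{s+1}(\T_L)\times H^s(\T_L)$. A \emph{first integral} is a function on a neighbourhood of $0$ in $\mathcal H^s$ which is constant along each solution as long as this solution stays in the neighbourhood.

\begin{theo}\label{main}
Let $n\geq1$, let $\Gamma\subset\R^n$ be any lattice and assume that $V$ is not exceptional. Then for all $L>0$ outside a countable set, and for all $s>n/2$:
\begin{itemize}
\item[(i)] the Taylor series at $0$ of every first integral of class $\mathcal C^\infty$ is a formal power series in $H$ and $P$;
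\item[(ii)] every analytic first integral is equal near $0$ to $\Phi(H,P)$, for an analytic function $\Phi$ of $n+1$ variables.
\end{itemize}
Conversely, if $V$ is exceptional and $s\geq2$, then (i) and (ii) fail for every $L$.
\end{theo}

Thus a single additional first integral, of any form and on any small ball, for uncountably many sizes of the torus, forces $V$ to be exceptional. For the series of \cite{HH} we obtain the following consequence.

\begin{coro}\label{time}
Let $V$, $L$ and $s$ be as in the first part of Theorem \ref{main}. Let $(\cF_t)_{t\geq0}$ be a uniformly bounded family of holomorphic functions on a ball centered at $0$ in the complexification of $\mathcal H^s$. Assume that, for each $t$, $\cF_t[u]_t=\cF_0[u]_0$ for all small enough solutions of (\ref{kg}). Then $\cF_t$ does not depend on $t$, and near $0$ it is an analytic function of $H$ and $P$.
\end{coro}

We do not know whether some values of $L$ really have to be excluded, and we say nothing about first integrals which are flat at $0$.

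The proof starts from Poincar\'e's principle \cite{Poi} that a resonance with a non zero coefficient constrains all first integrals. We apply it along the spatially homogeneous oscillations. Near the equilibrium the resonances we need have arbitrarily high order. Their coefficients cannot be computed for a general $V$, and they do vanish for (\ref{list}). The main idea is to add to a resonance many \emph{pairs} of waves with equal wave vectors and opposite frequencies. A pair carries no energy, so the resonance remains exact, and its wave vector is a free parameter. At leading order the coefficient is a sum over trees which is a rational function of these parameters, and we show that it is not zero by exhibiting a pole.

Section 1 contains this algebraic argument. In Section 2 we set up the expansion around the homogeneous solutions, and in Section 3 we construct the resonances. Statements (i) and (ii) are proved in Section 4. The last section deals with the exceptional potentials and with Corollary \ref{time}. Three auxiliary lemmas are postponed to the Appendix.

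Let us comment on earlier work. The list (\ref{list}) is classical. It goes back to Dodd and Bullough \cite{DB} and to Zhiber and Shabat \cite{ZhS}, who looked for \emph{local} conservation laws and symmetries. Among sums of exponentials it is also selected by the Painlev\'e test \cite{CMOR}. Dorey \cite{D} and Gabai et al.\ \cite{G} derived it from the absence of particle production at tree level; Proposition \ref{trees} is essentially their result, and our proof uses high energy limits as they do. The link between non local analytic invariants and the vanishing of amplitudes is due to Zakharov and Schulman \cite{ZS}, who use the resonant manifolds formed by a continuum of wave vectors. On $\T_L$ the distinct frequencies are rationally independent for all but countably many $L$. The Birkhoff normal form (see e.g.\ \cite{BG}) then yields infinitely many \emph{formal} first integrals for every $V$, so that no obstruction can be read from finitely many Taylor coefficients at the equilibrium. In finite dimension such series are known to diverge generically \cite{S,PM}, and specific systems, such as Klein--Gordon lattices, can be studied by differential Galois theory \cite{MRS,C}. We know of no published classification of the equations (\ref{kg}) by their first integrals which is free of a locality assumption.\\

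\noindent\textbf{Notations} --- All \emph{families} are finite and may have repeated elements. We write $+$ and $-$ for their union and difference, and $\pi\vdash S$ if $\pi$ is a partition of $S$. For $p=(p^0,\vec p)\in\C^{1+n}$ we set $p^2=(p^0)^2-\vec p\cdot\vec p$ and $\tilde p=(-p^0,\vec p)$. The mass shell is $\Sigma=\{p^2=1\}$, and $e:=(-1,\vec 0)\in\Sigma$. The sum of a family $S$ of momenta is $p_S$, and $\cV_r(q):=\{K\in\Sigma^r\,|\ p_K=q\}$. We set $\eps=1/L$ and $\Lambda=\{k\in\R^n\,|\ k\cdot\Gamma\subset2\pi\Z\}$. The mode $k\in\Lambda$ is $e^{i\eps k\cdot\vec x}$, and its free frequency is $\omega_k=\omega(\eps k)$, where $\omega(\vec p)=\sqrt{1+|\vec p|^2}$. A \emph{sphere} is the set of all vectors of $\Lambda$ with a given positive norm. Until Section 5, $V$ is not exceptional.

\section{Trees and their amplitudes}

\subsection{Feynman rules}
Set $V_j:=V^{(j)}(0)$. Let $R=(p_i)$ be a family of points of $\Sigma$, let $\eta_i$ be commuting symbols with $\eta_i^2=0$, and let $\eta^S=\prod_{i\in S}\eta_i$. The sum $\sum_{\emptyset\ne S\subset R}\eta^Su_S\,e^{i(p_S^0t+\vec p_S\cdot\vec x)}$, with $u_S=1$ if $|S|=1$, solves (\ref{kg}) if and only if
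\begin{equation}\label{rec}
(p_S^2-1)u_S=J_S:=\sum_{\pi\vdash S,\ |\pi|\geq2}V_{|\pi|+1}\prod_{B\in\pi}u_B .
\end{equation}
Assume that $p_R=0$. A \emph{channel} is a subfamily $S$ with $2\leq|S|\leq|R|-2$; it is \emph{on shell} if $p_S\in\Sigma$. When no channel is on shell, the \emph{amplitude} of $R$ is, for any $p\in R$,
\[
A(R):=J_{R-p}=\sum_{\rm trees}\ \prod_{\rm inner\ vertices}V_{\rm degree}\prod_{\rm inner\ edges}\frac1{p_S^2-1}.
\]
Here the trees have $R$ as set of leaves, their inner vertices have degree at least $3$, and $S$ is the channel cut off by the edge.

We will use the following \emph{factorization rule}. Let $Q=Q_1+Q_2$ be fixed. Let the non empty families $K_1,K_2$ tend to a limit at which the on shell channels of $Q+K_1+K_2$ are exactly the $Q'+K_1$, where $Q'\subset Q$ is a copy of $Q_1$, and their complements. A tree contains at most one of the corresponding edges. Hence, if $k$ is the limit of $-p_{Q_1+K_1}$ and $c\ge1$ is the number of these copies,
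\begin{equation}\label{fact}
(p_{Q_1+K_1}^2-1)\,A(Q+K_1+K_2)\longrightarrow c\,A(Q_1+K_1+\{k\})\,A(Q_2+K_2+\{-k\}).
\end{equation}

\subsection{A first non zero amplitude}
\begin{prop}\label{trees}
For some $r_0\geq5$ there is a family $R\in\cV_{r_0}(0)$ whose amplitude is defined and non zero.
\end{prop}
\begin{proof}
Assume that all these amplitudes vanish. We first take momenta in $\C^{1+1}$, in light cone coordinates, so that $p^2=p^+p^-$ and $p_i=(1/y_i,y_i)$. For a power series $W$ let
\[
\langle W\rangle_R:=\sum_{\pi\vdash R}W^{(|\pi|)}(0)\prod_{B\in\pi}u_B .
\]
Let $\cW$ be the space of all $W$ such that, for each $|R|\geq3$, $\langle W\rangle_R$ vanishes at the generic point of the hyperplane $p_R^-=\sum y_i=0$. At such a point all the $u_B$ are defined, $p_R^+\neq0$, and $p_B^-\neq0$ for $\emptyset\neq B\subsetneq R$.

Since $\langle V'\rangle_R=p_R^2u_R$, we have $V'\in\cW$. Next move $R$ slightly, so that $p_R^-=\delta\ne0$, and choose $p,p'\in\Sigma$ with $p+p'=-p_R$. Then $p^+p'^+=p_R^+/\delta$ and $p^++p'^+$ is bounded, so $p^+\to\infty$ as $\delta\to0$. Hence $(p+p_B)^2\to\infty$ for $\emptyset\neq B\subsetneq R$, and only the trees in which $p$ and $p'$ are attached to the same vertex survive in $A(R+\{p,p'\})$. Their sum is $\langle V''\rangle_R$. Thus $V''\in\cW$.

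Now let $W\in\cW$ with $W'(0)=0$. Add to $R$ a momentum with $y_0\to0$, keeping $y_0+\sum y_i=0$. The partition with a single block does not contribute to $\langle W\rangle$. Any other block $B$ which contains the new momentum has $u_B\to0$, unless it is a singleton. In the limit we get $\langle W'\rangle_R=0$, so $W'\in\cW$. For a general $W\in\cW$ we apply this to $W-W'(0)V'$ and we conclude again that $W'\in\cW$. So $V^{(j)}\in\cW$ for all $j\geq1$.

If $|R|=3$ and $\sum y_i=0$ then $u_{\{i,j\}}=-V_3y_iy_j/(y_1y_2+y_2y_3+y_3y_1)$. Therefore $\langle W\rangle_R=W'''(0)-V_3W''(0)$ when $W'(0)=0$. With $W=V^{(j)}-V_{j+1}V'$ we obtain the recursion of \cite{G},
\begin{equation}\label{gabai}
V_{j+3}=V_3V_{j+2}+(V_4-V_3^2)V_{j+1},\qquad j\geq1 .
\end{equation}
Lastly let the $y_i$ be the five fifth roots of unity. Then $(p_{\{i,j\}}^2-1)^{-1}$ equals $1/\varphi$ for the sides of the pentagon and $-\varphi$ for its diagonals, where $\varphi$ is the golden ratio. Hence $A=V_5-5V_3V_4+10V_3^3$, which is $3V_3(3V_3^2-V_4)$ by (\ref{gabai}). So $V_3=0$ or $V_4=3V_3^2$. Solving (\ref{gabai}), we find that $V'$ is linear or belongs to the list (\ref{list}). This is a contradiction if $n=1$.

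If $n\geq2$, take any generic $R$ in $\C^{1+1}$ with $|R|\geq3$. Let $q\neq0$ be orthogonal to $p_R$ in this plane, and let $q'$ be a unit vector orthogonal to the plane. Set $p,p'=-p_R/2\pm(tq+t'q')$, where $t'$ is chosen so that $p,p'\in\Sigma$. Since $q\cdot p_B\neq0$ for $\emptyset\ne B\subsetneq R$, the limit $t\to\infty$ gives $\langle V''\rangle_R=0$ as above. If now all ratios $y_{i+1}/y_i$ tend to infinity, then $u_B\to0$ for $|B|\geq2$, and so $V_{|R|+2}=0$. This rules out (\ref{list}), and $V'$ is linear, again a contradiction.
\end{proof}

\subsection{Adding free momenta}
A family $Q$ of points of $\Sigma$ is \emph{regular} if no subfamily with at least two elements has its sum on $\Sigma$, and if two subfamilies (possibly empty) with the same sum are always copies of each other. If moreover $Q\neq\emptyset$ then $p_Q\neq0$. By Lemma \ref{irr}, for $r\geq4$ the variety $\cV_r(-p_Q)$ is then irreducible and any $r-2$ of its $r$ momenta vary freely.

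\begin{lemm}\label{glue}
Let $Q\neq\emptyset$ be regular and let $r=(r_0-3)|Q|+2$. Then $A(Q+K)$ is defined and non zero for generic $K\in\cV_r(-p_Q)$.
\end{lemm}
\begin{proof}
The sum of two open pieces of $\Sigma$ has interior points, and no non zero translation preserves $\Sigma$. Hence:
\begin{itemize}
\item[$(*)$] if the sum of $j\geq1$ freely varying points of $\Sigma$ and of a constant $q$ stays on $\Sigma$, then $j=1$ and $q=0$.
\end{itemize}
Each channel, or else its complement, contains at most $r/2\le r-2$ elements of $K$. So $A(Q+K)$ is generically defined, by $(*)$ and regularity. If $|Q|=1$ it is non zero by Proposition \ref{trees}, since the complex Lorentz group is transitive on $\Sigma$.

Otherwise split $Q=Q_1+Q_2$ into non empty parts, for which the lemma holds by induction, with $r_1+r_2-2=r$. Let $Z_j$ be a dense Zariski open subset of $\cV_{r_j}(-p_{Q_j})$ which is smooth, on which the amplitude is defined and non zero, and on which the projections to $r_j-2$ factors are submersions. The set $Z$ of all $(K_1,K_2,k)$ with $(K_1,k)\in Z_1$ and $(K_2,-k)\in Z_2$ is a non empty manifold, whose projections to $Z_1$ and $Z_2$ are submersions. Let a channel $Q'+K_1'+K_2'$, with $K_j'\subset K_j$, be on shell on an open subset of $Z$.

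Suppose that $\emptyset\neq K_j'\neq K_j$ for both $j$. One of the families $K'_j$ and $K_j-K_j'$ has at most $r_j-3$ elements, and these vary freely when $k$ is fixed. This contradicts $(*)$. So, after taking the complement and exchanging the indices if necessary, $K_2'=\emptyset$. Regularity and $(*)$ then force $K_1'=K_1$. The sum of the channel is $p_{Q'}-p_{Q_1}-k$, so $p_{Q'}=p_{Q_1}$ by $(*)$, and $Q'$ is a copy of $Q_1$. Hence (\ref{fact}) applies at a generic point of $Z$, and its right hand side is not zero.
\end{proof}

\subsection{Adding pairs}
The \emph{pair} over $\vec k$ consists of the two momenta $(\pm\omega(\vec k),\vec k)$. Let $\Pi(\vec k_1,\dots,\vec k_r)$ be the union of the pairs over $\vec k_1,\dots,\vec k_r$.

\begin{prop}\label{pairs}
Let $Q$ be a regular family of real momenta. Assume that $e\in Q$, that $|Q|\geq6$ is even, and that $p_Q=(0,\vec q)$ with $\vec q\neq0$. Then, for some $r\geq3$ depending only on $|Q|$ and $r_0$, $A(Q+\Pi(\vec k_1,\dots,\vec k_r))$ is a non zero rational function on the affine space $\sum\vec k_i=-\vec q/2$.
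\end{prop}
\begin{proof}
By Lemma \ref{roots} and regularity no channel is identically on shell. The amplitude is rational because it is even in each $\omega(\vec k_i)$. It suffices to find a pole.

Write $|Q|=2m+2$ and $Q_1=Q-e$. Take generic real $\vec b_1,\dots,\vec b_m$, let $B=\Pi(\vec b_1,\dots,\vec b_m)$, and let $k\in\Sigma$ lie over $\vec k=\sum\vec b_j-\vec q/2$. The families
\[
Q_L=Q_1+\{k\},\qquad Q_R=B+\{e,-k\}
\]
have $2m+2$ elements each, and $p_{Q_R}=\tilde p_{Q_L}$. Apply Lemma \ref{roots} to the pairs over $\vec b_1,\dots,\vec b_m,-\vec k$. For $\emptyset\neq S\subset B+\{-k\}$ and for $q'$ in any fixed finite set of real vectors, it shows that $p_S+q'\in\Sigma$ only if
\begin{equation}\label{alt}
|S|=1\hbox{ and }q'=0,\qquad\hbox{or}\qquad S=B+\{-k\}\hbox{ and }q'=-p_Q .
\end{equation}
Moreover subfamilies of $Q+B+\{k\}$, or of $Q+B+\{-k\}$, which are not copies of each other have distinct sums. Indeed the $\vec b_j$ are free, and the functions $1$, $\omega(\vec b_j)$, $\omega(\vec k)$ are linearly independent. It follows that $Q+B$, $Q_L$ and $Q_R$ are regular. By Lemma \ref{glue} and irreducibility, for $r'=(r_0-3)|Q|+2$ and generic $K=(p_i)\in\cV_{r'}(-p_{Q_L})$ we have
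\[
A(Q_L+K)\,A(Q_R+\tilde K)\neq0 .
\]
The family $B+K+\tilde K$ consists of $r=m+r'$ pairs. We determine the on shell channels of $Q+B+K+\tilde K$.

The sum of a channel is $p_{Q'+B'}+\sum\gamma_i(p_i)$, where $Q'\subset Q$, $B'\subset B$, and $\gamma_i(p)$ is one of $0$, $p$, $\tilde p$, $p+\tilde p$. Since $r'\geq5$, two of the $\gamma_i$ are equal to the same map $\gamma$. Passing to the complement if necessary, $\gamma$ is $0$ or the identity. The sum of the channel is then
\[
q''+\sum(\gamma_i-\gamma)(p_i),\qquad q'':=p_{Q'+B'}-\gamma(p_{Q_L}),
\]
and the $p_i$ which really occur here vary freely. A non zero map $\gamma_i-\gamma$ sends $\Sigma$ onto $\Sigma$, onto the time axis or onto the spatial hyperplane, while $\Sigma$ contains no lines other than null ones. Using also $(*)$, we see that the channel is on shell only if all $\gamma_i=\gamma$ and $q''\in\Sigma$, or if exactly one $\gamma_i-\gamma$ is non zero, this map preserves $\Sigma$, and $q''=0$.

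If $\gamma=0$, the regularity of $Q+B$ leaves only singletons, which are not channels. If $\gamma$ is the identity, then $q''\neq0$. By (\ref{alt}), $q''\in\Sigma$ requires either $B'=\emptyset$ and $p_{Q'}=p_{Q_1}$, or $B'=B$ and $p_{Q'}=-e$. In the last case $Q'=\{-e\}$, so that $\{e,-e\}\subset Q$ has sum zero, which regularity forbids. So the on shell channels are the $Q'+K$, with $Q'$ a copy of $Q_1$, and their complements. Now (\ref{fact}) gives a pole.
\end{proof}

\section{The analytic setting}

\subsection{Homogeneous solutions and waves}
For $|\rho|<\rho_0$ small, let $\phi$ be the solution of $\ddot\phi+V'(\phi)=0$ with $\phi(0)=2\rho$ and $\dot\phi(0)=0$. It is even and $2\pi$-periodic in $\theta=\Omega t$, where $\Omega$ is analytic in $\rho$ and $\Omega(0)=1$. We may assume $V''(\phi)>0$. In the mode $k$, the linearization of (\ref{kg}) at $\phi$ is the Hill operator
\[
\cL_k=\Omega^2\partial_\theta^2+V''(\phi)+\eps^2|k|^2 .
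\]
We refer to \cite{MW} for its classical theory. Its multipliers are the roots of $\mu+\mu^{-1}=T_k$, where the discriminant $T_k$ is analytic in $\rho$ and entire in $\eps^2|k|^2$. Since $\cL_0\dot\phi=0$, we have $T_0=2$. A mode $k\neq0$ is \emph{stable} if $|T_k|<2$, \emph{unstable} if $|T_k|>2$, and \emph{marginal} otherwise.

The multipliers of a stable mode are $e^{\pm2\pi i\nu_k}$, where the rotation number $\nu_k$ is locally analytic and equals $\omega_k$ at $\rho=0$. For $\xi>0$ with $2\xi\notin\Z$,
\begin{equation}\label{curve}
\nu_k=\xi\quad\Longleftrightarrow\quad\eps^2|k|^2=\tau_\xi(\rho),
\end{equation}
where $\tau_\xi$ is an eigenvalue of $-\Omega^2\partial_\theta^2-V''(\phi)$ acting on functions with multiplier $e^{2\pi i\xi}$. These eigenvalues are simple, so $\tau_\xi$ is analytic on the whole interval $(-\rho_0,\rho_0)$. We have $\tau_\xi(0)=\xi^2-1$, and $\tau_\xi$ never vanishes because $T_0=2$. Hence $\nu_k>1$.

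\begin{lemm}\label{hill}
(a) There is a countable set $\cE_0$ such that, if $\eps\notin\cE_0$, every mode $k\neq0$ is stable at $\rho=0$ and has a discriminant which is not constant in $\rho$.\\
(b) Fix $\rho$, $\eps$ and $k,k'\in\Lambda$ with $k'\neq0$. The set of $t\in\N$ such that $k+tk'$ is stable has density one.
\end{lemm}
\begin{proof}
(a) The condition $2\omega_k\in\Z$ excludes countably many $\eps$. Suppose that $T_k$ is constant in $\rho$ for uncountably many $\eps$. Then, for each $\rho$, the discriminant is the same entire function of $\eps^2|k|^2$ as for $\rho=0$, and there is no open spectral gap. By Borg's theorem \cite{B}, a real periodic potential without open gaps is constant. So $V''$ is constant, which is excluded.

(b) Let $c>0$ be the mean of $V''(\phi)$. The ends of the $j$-th gap are $\Omega^2j^2/4-c+o(1)$. So if $k+tk'$ is not stable, then
\[
\frac2\Omega\sqrt{c+\eps^2|k+tk'|^2}=c_1t+c_2+\frac{c_3}t+O(t^{-2}),\qquad c_3>0,
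\]
is within $o(1/t)$ of an integer. If $c_1$ is irrational this happens on a set of density zero, by equidistribution. If $c_1$ is rational, $c_1t+c_2$ takes finitely many values modulo $1$, and it happens only finitely often.
\end{proof}

A \emph{wave} is a couple $w=(k,\sigma)$, with $k\in\Lambda\setminus\{0\}$ and $\sigma=\pm$; its conjugate is $\bar w=(-k,-\sigma)$. If $k$ is stable, let $\psi_w$ be the solution of $\cL_k\psi=0$ with multiplier $\mu_w=e^{2\pi i\sigma\nu_k}$. Since $\phi$ is even, $\psi_w(-\theta)$ is the other Floquet solution. Hence we can normalize $\psi_w(0)=1$, and then
\[
\kappa_w:=\partial_\theta\psi_w(0)=-\kappa_{\bar w}\neq0 .
\]
For a family $S$ of waves we set $k_S=\sum k$, $\omega_S=\sum\sigma\omega_k$, $\nu_S=\sum\sigma\nu_k$ and $\mu_S=\prod\mu_w$. The \emph{weight} of $S$ assigns to each sphere the sum of the signs of the waves of $S$ in this sphere. It determines $\mu_S$. By the linear independence of square roots, $\omega_S$ is independent of $\eps$ only if the weight is zero.

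\begin{defi}
A non empty family $S$ is \emph{resonant} at $(\rho,\eps)$ if $\mu_S$ is a multiplier of $\cL_{k_S}$. It is \emph{trivial} if $k_S=0$ and $S$ has weight zero, or if $S+w$ has weight zero for a wave $w$ with wave vector $-k_S$.
\end{defi}
Trivial families are always resonant. At $\rho=0$, resonance means that $\omega_S\pm\omega_{k_S}\in\Z$ for one of the two signs.

\subsection{Jets of solutions}
Let $E$ be a family of stable waves. A \emph{jet} on $E$ is a solution of (\ref{kg}) of the form $\phi+\sum_{\emptyset\neq S\subset E}\eta^Su_S(\theta)e^{i\eps k_S\cdot\vec x}$ with $u_{\{w\}}=\psi_w$. This means that
\begin{equation}\label{jet}
\cL_{k_S}u_S=-J_S,\qquad J_S:=\sum_{\pi\vdash S,\ |\pi|\geq2}V^{(|\pi|+1)}(\phi)\prod_{B\in\pi}u_B .
\end{equation}
Denote by $[u_S]_t$ the Cauchy data of $u_Se^{i\eps k_S\cdot\vec x}$. Let $F$ be a smooth first integral defined along $\phi$, and extend its derivatives by complex multilinearity. Differentiating the conservation law with respect to the Cauchy data, we find that
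\begin{equation}\label{cons}
\sum_{\pi\vdash E}d^{|\pi|}F_{[\phi]_t}\big(([u_S]_t)_{S\in\pi}\big)\quad\hbox{does not depend on }t .
\end{equation}

\subsection{Elimination of the unstable modes}
Fix $\eps\notin\cE_0$. Each mode is marginal only for isolated values of $\rho$. We write Cauchy data as $(y,v)$, where $y\in\R^2$ is the mean value and $v$ has mean zero. Over each orbit of the plane $v=0$ we split $v=v^c+v^h$ into stable and unstable modes. We look for a formal centre manifold $v^h=\Theta(y,v^c)$, that is, a formal series of order at least $2$ in $v^c$ which commutes with translations and has an invariant graph.

Consider the term of $\Theta$ which is multilinear in given stable modes $k_1,\dots,k_j$, with $k_1+\dots+k_j$ unstable. Along each orbit it satisfies a linear differential equation. The forcing involves finitely many terms of lower degree, all of them in modes which are partial sums of the $k_i$. The multipliers of the homogeneous equation do not have modulus one, so there is a unique periodic solution. By induction, this term is thus well defined and analytic in $y$ wherever no partial sum of the $k_i$ is marginal.

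For a smooth first integral $F$ we define the formal series
\[
\hat F(y,v):=F\big(y,v^c+\Theta(y,v^c)\big).
\]
Each of its coefficients is smooth in $y$ wherever no partial sum of the corresponding modes is marginal. It coincides with the Taylor coefficient of $F$ wherever all these partial sums are stable or zero, in particular for $\rho$ small enough.

\begin{lemm}\label{centre}
Consider a jet such that no $k_S$ is marginal and all $[u_S]_t$ have polynomial growth on $\R$. Then the sum (\ref{cons}) is unchanged if $F$ is replaced by $\hat F$.
\end{lemm}
\begin{proof}
Expand $v^h-\Theta(y,v^c)$ in the monomials $\eta^S$, and suppose that $S$ is minimal with a non zero coefficient. Since the graph is invariant, this coefficient solves the linearized equation in the unstable mode $k_S$. It has polynomial growth, so it is zero, a contradiction. Hence the jet lies in the graph.
\end{proof}

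\section{Resonances with a non zero amplitude}

\subsection{The main result}
Fix $N\geq1$ and a non empty finite union of spheres $\Lambda_0$, with largest radius $d$. The letter $M$ will denote any family of at most $N$ waves with wave vectors in $\Lambda_0$. Let $a,b\in\Lambda$ be of one of the following types:
\begin{itemize}
\item[I.] $a\in\Lambda_0$ and $b=0$;
\item[II.] $b\in\Lambda_0$, $|a|>2d$, and $|a+c|\neq|a|$ for all $c\in\Lambda$ with $0<|c|\leq4d$.
\end{itemize}
Given an odd prime $\ell$, let $G_0$ consist of $2\ell$ copies of $\alpha:=(a,+)$ and, in type II, of the two waves $(b,\pm)$. Let $G$ be the union of $G_0$ and of $2r$ \emph{high} waves $(k_i,\pm)$, where
\begin{equation}\label{sum}
k_1+\dots+k_r=-\ell a-b
\end{equation}
and $|k_i|>\max(d,|a|)$. Then $k_G=0$ and $\mu_G=e^{4\pi i\ell\nu_a}$.

In type I the only \emph{variant} of $G$ is $G$. In type II a variant is obtained by replacing $(b,+),(b,-)$ by $(c,+),(c',-)$, where $c,c'\in\Lambda_0$, $|c|=|c'|$ and $c+c'=2b$. A family $S$ is \emph{critical} if $S+w_S$ is a variant of $G$ for some wave $w_S$, which is then unique.

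Assume that $\mu_G=1$ and that no $S\subset G$ with $2\leq|S|\leq|G|-2$ is resonant. For these $S$, (\ref{jet}) has a unique solution $u_S$ with multiplier $\mu_S$, and we define
\[
\cA:=\frac1{2\pi}\int_0^{2\pi}\psi_w\,J_{G-w}\,d\theta,\qquad w\in G .
\]
This is a sum over the trees with set of leaves $G$. It does not depend on $w$, because $\int_0^{2\pi}f\,\cL_k^{-1}g=\int_0^{2\pi}g\,\cL_k^{-1}f$ when $f$ and $g$ have inverse multipliers, which allows us to move the root of each tree.

\begin{defi}
For a given $\eps$, we call $(\rho_*,G)$ a \emph{clean resonance} if at $\rho=\rho_*$ the modes of $\Lambda_0$ and of $G$ are stable, $\mu_G=1$, and the following holds for all $M$:
\begin{itemize}
\item[(C1)] no $k_S$, for $S\subset G+M$, is marginal;
\item[(C2)] every resonant $S\subset G+M$ with $|S|<|G|$ is trivial or critical, and the only resonant proper subfamilies of a critical $S\subset G+M$ are singletons;
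\item[(C3)] $\cA\neq0$.
\end{itemize}
\end{defi}

\begin{theo}\label{res}
There is a countable set $\cE\supset\cE_0$, depending only on $V$ and $\Gamma$, such that the following holds for $\eps\notin\cE$ and all $N,\Lambda_0,a,b$ as above. Every open interval of values of $\rho$ on which $a$ and the modes of $\Lambda_0$ are stable contains clean resonances with arbitrarily large $\ell$.

Moreover, in type II, let $b_1+b_2=b_3+b_4$, with $b_j\in\Lambda_0$. Then the resonances for $b=b_1,\dots,b_4$ can be chosen with the same $\rho_*,\ell,r,k_3,\dots,k_r$, and with $(k_1,k_2)$ of the respective forms $(k,l)$, $(k',l')$, $(k,l')$, $(k',l)$.
\end{theo}

\subsection{Proof of Theorem \ref{res}}
For $\xi=h/\ell>1$, with $h$ prime to $\ell$, we have $\mu_G=1$ along the curve $\eps^2|a|^2=\tau_\xi(\rho)$. We call its point $(0,\eps_0)$, where $\omega_a=\xi$, the \emph{endpoint}. We first arrange everything near the endpoint, and then continue analytically along the curve. We will use the following remark.
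\begin{itemize}
\item[$(**)$] A trivial subfamily of a variant of $G$ which contains no high wave is a singleton.
\end{itemize}
Indeed its weight is zero or is that of a single wave. The only other candidates are thus $\{(c,+),(c',-)\}$ and $\{\alpha,(c,+),(c',-)\}$ in type II, and these are not trivial since $b\neq0$ and $|a+2b|\neq|a|$.\\

\noindent\emph{Step 1: choice of $\xi$} --- Let $\eps\notin\cE_0$. On the given interval $\nu_a$ is not constant, so its range contains a compact interval $I\subset(1,\infty)$ of positive length. View the frequencies at the endpoint as functions of $\xi$, and consider the functions
\begin{equation}\label{g}
j\xi+\nu\pm\omega_{ja+c}\qquad\hbox{and}\qquad2\omega_{ja+c},
\end{equation}
where $|j|\leq2\ell$, $c\in\Lambda$, $|c|\leq(N+4)d$, and $\nu$ is a sum of at most $N+2$ terms $\pm\omega_k$, $k\in\Lambda_0$. By Lemma \ref{arith}, for every large prime $\ell$ there is $\xi=h/\ell\in I$, with $h$ prime to $\ell$, at which none of the non constant functions (\ref{g}) is an integer. Choose $\rho_*$ in the given interval such that $\nu_a=\xi$.

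Let $Q$ consist of the momenta $(\sigma\omega_k,\eps_0k)$ of the waves of $G_0$ at the endpoint, and of $2h$ copies of $e$. We claim that $Q$ is regular. If a subfamily has its sum on $\Sigma$, its waves, if any, form a resonant family. This family is trivial by the choice of $\xi$, hence a singleton by $(**)$. Since $2\omega_k\notin\Z$ for the waves of $G_0$, the subfamily has only one element. Next, the spatial part of the sum of a subfamily determines how many waves over $a$ and over $b$ it contains, because $|a|>2|b|$. The energy then determines the rest, because $2\omega_b\notin\Z$ in type II. This proves the claim. As $p_Q=(0,2\eps_0(\ell a+b))\neq0$, Proposition \ref{pairs} applies to $Q$. We take the integer $r$ which it provides; it is the same for $b_1,\dots,b_4$.\\

\noindent\emph{Step 2: choice of the high waves} --- Let $K=(k_1,\dots,k_r)$ vary subject to (\ref{sum}). At the endpoint, the expressions $\omega_S\pm\omega_{k_S}$ and $2\omega_{k_S}$, for $S\subset G+M$, form a finite set of algebraic functions of $K$. We require that none of the non constant ones be an integer, and that $A(Q+\Pi(\eps_0K))\neq0$.

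Lattice points are Zariski dense. So there is a lattice line $K=K^0+tK^1$, $t\in\N$, on which these functions remain non constant and the amplitude is not identically zero. Along it each of the functions is a constant plus a non zero combination of irrational square roots of quadratic polynomials. Hence it is not affine, and it has the form $c_1t+c_2+\chi(1/t)$, with $\chi$ analytic, $\chi(0)=0$ and $\chi\not\equiv0$. As in Lemma \ref{hill}(b), it is an integer only on a set of density zero. Each $k_i$ is non constant on the line, so the same lemma shows that, on a set of density one, the $k_i$ are large and stable at $(\rho_*,\eps)$. We fix a $K$ with all these properties.

For the last assertion of the theorem, start from $K=(k,l,k_3,\dots,k_r)$ for $b_1$, and set $k'=k+b_1-b_4$ and $l'=l+b_1-b_3$. The four tuples of the statement satisfy their respective constraints (\ref{sum}). They are fixed translates of $K$, so the argument applies to all four at once.\\

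\noindent\emph{Step 3: resonances at the endpoint} --- Condition (C1) holds at the endpoint: by Step 2 if $k_S$ depends on $K$, and by Step 1 otherwise. To prove (C2), let $S\subset G+M$ be resonant, with $|S|<|G|$. By Step 2, the integer $\omega_S\pm\omega_{k_S}$ is constant as a function of $K$. By Lemma \ref{roots} there are four cases:
\begin{enumerate}
\item $S$ contains no high wave;
\item $S$ contains exactly one high wave $w$, with $k_{S-w}=0$ and $\omega_{S-w}\in\Z$;
\item $S$ contains all the high waves;
\item $S$ contains all the high waves but one, $w$, with $k_{S+w}=0$ and $\omega_{S+w}\in\Z$.
\end{enumerate}
In each case the resonance says that a function of the first kind in (\ref{g}) is an integer. Here $j$ is the number of copies of $\alpha$ that $S$ takes from $G$, diminished by $2\ell$ in cases 3 and 4. By Step 1 this function of $\xi$ is constant. In cases 1 and 2 this means that $S$ is trivial. In cases 3 and 4 it means that, by adding to $S$ a wave over $-k_S$ (or nothing if $k_S=0$), we get a family $G'$ with the same weight as $G$. This family contains all the high waves, and satisfies $k_{G'}=0$ and $|G'|\leq|G|$.

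In type I, the rest of $G'$ must consist of $2\ell$ positive waves in the sphere of $a$. Their wave vectors add up to $2\ell a$, so $G'=G$. In type II, the only waves of $S$ in the sphere of $a$ are copies of $\alpha$. So the waves of $G'$ in this sphere are $2\ell-1$ copies of $\alpha$ and one wave $(a',+)$. The remaining waves which are not high have weight zero, and there are at most two of them. If there are any, one of them belongs to $S$, so both lie over $\Lambda_0$. Their wave vectors add up to $2b+a-a'$. Hence $|a-a'|\leq4d$, so $a'=a$ and $G'$ is a variant of $G$. In both types $|G'|=|G|$, and $S$ is critical.

A resonant proper subfamily of a critical family is too small for cases 3 and 4. It thus falls under case 1 or 2, and is a singleton by $(**)$. So (C2) holds at the endpoint.\\

\noindent\emph{Step 4: the amplitude near the endpoint} --- We show that, along the curve,
\begin{equation}\label{lead}
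\cA=\frac{\rho^{2h}}{(2h)!}\,A\big(Q+\Pi(\eps_0K)\big)+O(\rho^{2h+1}).
\end{equation}
(That a homogeneous solution generates the trees with particles at rest is an observation of Brown \cite{Br}.) Call a function of $(\rho,\theta)$ \emph{graded} if, for each $j$, its coefficient of $\rho^j$ is a trigonometric polynomial of degree at most $j$. Its \emph{symbol} is the series in $\zeta$ whose $j$-th coefficient is that of $\rho^je^{-ij\theta}$. The symbol is multiplicative, and it replaces a function of $\rho$ alone by its value at $0$.

The functions $\phi$ and $e^{-i\nu_S\theta}u_S$, for $S\subset G$ and $|S|\leq|G|-2$, are analytic in $\rho$ near $0$. They are graded, as one sees by solving their equations order by order. Indeed at $\rho=0$ the operators have constant coefficients. By Step 3 they are invertible on each harmonic $e^{ij\theta}$, except for $j=\pm1$ in the case of $\phi$ and for $j=0$ in the case of a singleton.

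The symbols satisfy the same equations, with $\Omega$, $\eps$ and $\nu_S$ frozen at the endpoint, and with $\zeta$ standing for the plane wave of momentum $e$. The symbol of $\phi$ is $\zeta+O(\zeta^2)$. After the substitution $\zeta=\eta_1+\dots+\eta_{2h}$, these equations become (\ref{rec}). Every tree with set of leaves $Q+\Pi(\eps_0K)$ is obtained in exactly one way by grafting branches whose leaves are copies of $e$ onto the vertices and edges of a tree with set of leaves $G$. So the coefficient of $\zeta^{2h}$ in the symbol of the graded function $e^{-2ih\theta}\psi_wJ_{G-w}$ is $A(Q+\Pi(\eps_0K))/(2h)!$. This gives (\ref{lead}).\\

\noindent\emph{Step 5: continuation} --- The curve and the operators $\cL_k$ extend holomorphically to a connected complex neighbourhood of $(-\rho_0,\rho_0)$. Remove the discrete set where $T_k^2=4$ for one of the finitely many non zero modes in (C1). On a connected finite covering of what remains, the multipliers and the normalized Floquet solutions, continued from the endpoint, are holomorphic, and $\cA$ is meromorphic. By (\ref{lead}), $\cA\not\equiv0$. Each relation $\mu_S+\mu_S^{-1}=T_{k_S}$ which fails at the endpoint fails outside a countable set.

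Hence (C1)--(C3) hold at all points of the curve but countably many, which we call \emph{bad}, for the labelling of the multipliers given by the continuation. In the sphere of $a$ this labelling is the usual one, since $\mu_\alpha$ is constant along the curve. In any other sphere it is irrelevant, because exchanging the two labels preserves $G$ and permutes the families $M$ and the variants.

The endpoint conditions of Steps 1 and 2 involve only the tuple $(N,\Lambda_0,a,b,\ell,h,K)$, and there are countably many such tuples. Let $\cE$ be the union of $\cE_0$ and of the values of $\eps$ at the bad points of all tuples which satisfy these conditions. If $\eps\notin\cE$, the point $(\rho_*,\eps)$ of Step 1 lies on the curve by (\ref{curve}) and is not bad. So $(\rho_*,G)$ is a clean resonance. \hfill$\blacksquare$

\section{Conserved quantities}
We fix $\eps\notin\cE$. Let $N\geq1$, and let $F$ be a smooth first integral such that all the coefficients of $\hat F$ of degree less than $N$ in $v$ vanish for $0<\rho<\delta$. Let $f$ be the part of degree $N$ of $\hat F$ at $y=(2\rho,0)$. In a stable mode $k$, denote by $u_k,u_k'$ the Fourier coefficients of $u$ and $\partial_\theta u$, and introduce the coordinates $z_w$ by
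\[
u_k=\sum_{w=(k,\pm)}z_w,\qquad u_k'=\sum_{w=(k,\pm)}\kappa_wz_w .
\]
We set
\[
X_w:=\frac1{\kappa_w}\frac{\partial f}{\partial z_{\bar w}},\qquad
D_k:=\frac12(u_k'u_{-k}-u_ku_{-k}')=\sum_{w=(k,\pm)}\kappa_wz_wz_{\bar w}.
\]
Then $D_{-k}=-D_k$, and $P$ is a non zero multiple of $\sum kD_k$. For a family $S$ we use the multi-index notations $z^S$, $\partial^S$ and $S!$.

\subsection{The constraint given by a resonance}
\begin{lemm}\label{residue}
Let $(\rho_*,G)$ be a clean resonance, with $0<\rho_*<\delta$. Let $|M|=N-1$, $w_0\in G$ and $E=G-w_0+M$, and assume that $\mu_E$ is not constant in $\rho$. Then, at $\rho_*$, the coefficient of $z^M/z_{w_0}$ in
\[
\sum_{w\in G}\frac{X_w}{z_w}
\]
is a linear combination of the numbers $\partial^{E-S+\bar w_S}f$, where $S\subset E$ is critical and $S+w_S$ is not a copy of $G$. In particular it vanishes in type I.
\end{lemm}
\begin{proof}
Let $\mathcal T$ be the shift $\theta\mapsto\theta+2\pi$. For $\rho$ near $\rho_*$ we construct by induction a jet on $E$ in which each $u_S$ is annihilated by a power of $\mathcal T-\mu_S$. By the induction hypothesis, $(\mathcal T-\mu_S)^jJ_S=0$ for some $j$. Let $u^0$ solve (\ref{jet}) with zero Cauchy data. Then $(\mathcal T-\mu_S)^ju^0$ lies in $\ker\cL_{k_S}$. Write it as $g_1+g_2$, where $g_1$ lies in the generalized eigenspace of $\mathcal T$ for $\mu_S$, and $g_2$ in the invariant complement. We set $u_S=u^0-(\mathcal T-\mu_S)^{-j}g_2$.

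If $|S|<|G|$ and $S$ is not critical, then by (C2) $S$ and all its subfamilies are trivial or non resonant at $\rho_*$. The splittings above are then continuous at $\rho_*$, and so is $u_S$.

Let now $S$ be critical and $w=w_S$. By (C2), $J_S$ is continuous at $\rho_*$ and has the multiplier $\mu_S=\mu_G/\mu_w$. For $\rho\neq\rho_*$ close to $\rho_*$ we have $\mu_G\neq1$, so $S$ is not resonant and $u_S$ has the same multiplier. Write $W(\psi,u)=\psi\,\partial_\theta u-u\,\partial_\theta\psi$. Integrating over a period, we get
\[
\Omega^2(\mu_G-1)\,W(\psi_w,u_S)|_{\theta=0}=-\int_0^{2\pi}\psi_wJ_S\,d\theta .
\]
The same identity holds for $\psi_{\bar w}$, with $\mu_G\mu_w^{-2}$ in place of $\mu_G$, and it shows that $W(\psi_{\bar w},u_S)|_{\theta=0}$ stays bounded. Since $W(\psi_w,\psi_{\bar w})=-2\kappa_w$, it follows that $(\mu_G-1)[u_S]_0$ tends, as $\rho\to\rho_*$, to a multiple of the Cauchy data of the wave $\bar w$. If $S+w$ is a copy of $G$, the factor is $\pi\cA/(\Omega^2\kappa_w)$.

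The sum (\ref{cons}) is constant in time and is annihilated by a power of $\mathcal T-\mu_E$. For $\rho\neq\rho_*$ close to $\rho_*$ we have $\mu_E\neq1$, so this sum is zero. By (C1) and Lemma \ref{centre} we may replace $F$ in it by $\hat F$, whose relevant coefficients are smooth at $\rho_*$. Only the partitions with at least $N$ blocks remain. Since $|E|=|G|+N-2$, their blocks have at most $|G|-1$ elements, and if one block is critical then the $N-1$ others are singletons. We set $t=0$, multiply by $\mu_G-1$ and let $\rho\to\rho_*$. This gives a linear relation between the numbers $\partial^{E-S+\bar w_S}f$, for $S$ critical.

If $w$ has multiplicity $m_w$ in $G$, the number of copies of $G-w$ in $E$ is $m_w\,E!/(G!\,(E-G+w)!)$, or zero if there is none. So the terms in which $S+w_S$ is a copy of $G$ add up to $\pi\cA\,E!/(\Omega^2G!)$ times the coefficient of $z^E/z^G=z^M/z_{w_0}$ in $\sum_{w\in G}X_w/z_w$. We conclude by (C3).
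\end{proof}

We will take $w_0\in G_0$. Then $\mu_E=\mu_M\mu_{w_0}^{-1}e^{4\pi i\ell\nu_a}$. Since there are finitely many $M$ and $\nu_a$ is not constant, the hypothesis on $\mu_E$ holds on a given interval as soon as $\ell$ is large.

\subsection{The leading term}
Call $\rho$ \emph{ordinary} if no mode is marginal. All but countably many $\rho$ are ordinary.

\begin{prop}\label{leading}
For every ordinary $\rho\in(0,\delta)$, $f$ is a polynomial in $P(v^c)$.
\end{prop}
\begin{proof}
Let $\Lambda_0$ be a finite union of spheres which are stable at the given $\rho$. We work on a small interval around $\rho$, on which they remain stable and on which the restriction of $f$ to the modes of $\Lambda_0$ is continuous. All identities below are understood after restriction to these modes.

\emph{Step 1} --- Let $a\in\Lambda_0$ and take a clean resonance of type I. Lemma \ref{residue}, with $w_0=\alpha$ and all $M$, gives at $\rho_*$
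\[
X_\alpha=Yz_\alpha,\qquad Y:=-\frac1{2\ell}\sum_{w\ {\rm high}}\frac1{\kappa_w}\frac{\partial^2f}{\partial z_w\partial z_{\bar w}} .
\]
The same holds for the first integrals obtained from $F$ by the symmetries $t\mapsto-t$ and $\vec x\mapsto-\vec x$. These act on the waves by $(k,\sigma)\mapsto(k,-\sigma)$ and $(k,\sigma)\mapsto(-k,\sigma)$, and each of them changes the sign of the differential operator which defines $Y$. Transforming back, we get
\[
X_{(a,\sigma)}=Yz_{(a,\sigma)},\qquad X_{(-a,\sigma)}=-Yz_{(-a,\sigma)},\qquad\sigma=\pm .
\]
In other words $d_af=Y\,dD_a$, where $d_a$ is the differential in the four variables of the modes $\pm a$. Thus $d_af\wedge dD_a=0$. By Theorem \ref{res} this holds for a dense set of $\rho_*$, hence at $\rho$. The non zero level sets of the non degenerate quadratic form $D_a$ in $\C^4$ are connected, so $f$ is a polynomial in $D_a$ and in the other variables. As $a$ and $\Lambda_0$ are arbitrary, on any finite set of stable modes $f$ is a polynomial in the $D_k$.

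In particular $f=0$ if $N$ is odd, and we assume now that $N$ is even. The monomials of $f$ are \emph{balanced}, i.e.\ invariant under $w\mapsto\bar w$. Since ordinary values of $\rho$ are dense, a non balanced coefficient vanishes wherever it is defined. Set $\lambda_k=\partial f/\partial D_k$, so that $\lambda_{-k}=-\lambda_k$ and $X_{(k,\sigma)}=\lambda_kz_{(k,\sigma)}$.

\emph{Step 2} --- Let $b_1+b_2=b_3+b_4$ in $\Lambda_0$. By Lemma \ref{hill}(b) we can choose $a$ of type II which is stable near $\rho$. Take the four clean resonances of Theorem \ref{res}. For each $b=b_j$ we apply Lemma \ref{residue} with $w_0=(b,+)$ and $M=M_0+w_0$, where $M_0$ is balanced. If $G'=S+w_S$ is a variant, then
\[
E-S+\bar w_S=M_0+w_S+\bar w_S+G-G',
\]
and this family is balanced only if $c=c'=b$. So the coefficient of $z^{M_0}$ in $\sum_{w\in G}X_w/z_w$ vanishes. Add these relations for $b_1,b_2$ and subtract those for $b_3,b_4$. The contributions of $\alpha$ and of the high waves cancel. Since $M_0$ is arbitrary, we get
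\[
\lambda_{b_1}+\lambda_{b_2}=\lambda_{b_3}+\lambda_{b_4}
\]
at $\rho_*$, and hence at $\rho$ by density.

As $\Lambda_0$ is arbitrary, this holds at every trigonometric polynomial $v^c$, for all stable $b_j$ with $b_1+b_2=b_3+b_4$. By Lemma \ref{hill}(b), every finite subset of $\Lambda$ has a translate which consists of stable modes. So $\beta(c):=\lambda_{b+c}-\lambda_b$, for $b$ and $b+c$ stable, is a well defined additive function of $c\in\Lambda$. Moreover $2\lambda_b=\lambda_b-\lambda_{-b}=\beta(2b)$. Thus $\lambda_k$ is linear in $k$. This means that $f$, as a polynomial in the $D_k$, is constant on the fibres of the linear map $(D_k)\mapsto\sum kD_k$.
\end{proof}

\subsection{Proof of statements (i) and (ii) of Theorem \ref{main}}
Let $F$ be a smooth first integral. We show by induction on $N$ that there are smooth functions $c_j$, $j\in\N^n$, and numbers $\delta_N>0$ such that, for
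\[
F_N:=F-\sum_{2|j|<N}c_j(H)P^j,
\]
the coefficients of $\hat F_N$ of degree less than $N$ vanish for $0<\rho<\delta_N$.

A smooth function of $y$ near $0$ which is constant on the orbits is a smooth function of the energy, by the Morse lemma and Whitney's theorem on even functions. Applied to $F(y,0)$, this gives $c_0$ and the case $N=1$.

Assume the statement for $N$. By (\ref{cons}) and Lemma \ref{centre}, the part of degree $N$ of $\hat F_N$ is invariant under the linearized flow, and so is $P(v^c)$. By Proposition \ref{leading}, over the ordinary orbits this part is equal to $\sum_{2|j|=N}c_jP(v^c)^j$, where the $c_j$ are constant on each orbit. The $c_j$ can be read from the modes $\pm e_1,\dots,\pm e_n$, where $(e_i)$ is a basis of $\Lambda$. For $\rho$ smaller than some $\delta_{N+1}\le\delta_N$, all sums of at most $N$ of these vectors are stable or zero, so the corresponding coefficients are Taylor coefficients of $F_N$ itself. Hence the $c_j$ are smooth functions of $y$ near $0$, and thus smooth functions of the energy. As $H(y,v)=H(y,0)+O(v^2)$, subtracting $\sum_{2|j|=N}c_j(H)P^j$ removes the terms of degree $N$ for ordinary $\rho$. By continuity it removes them wherever they are defined. This completes the induction.

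Each coefficient of $\hat F_N$ is a Taylor coefficient of $F_N$ for small $\rho$, and trigonometric polynomials are dense in $\mathcal H^s$. So all derivatives of $F_N$ of order less than $N$ vanish at $0$. This proves (i).

For (ii) we use the following theorem of Eakin and Harris \cite{EH}: if $\varphi:(\C^p,0)\to(\C^q,0)$ is a holomorphic germ of generic rank $q$, and if $\Phi$ is a formal power series such that $\Phi\circ\varphi$ converges, then $\Phi$ converges. We apply it to the series $\Phi$ given by (i) and to the restriction of $(H,P)$ to the modes $0,\pm e_1,\dots,\pm e_n$, which has generic rank $n+1$. Then $F$ and $\Phi(H,P)$ are analytic and have the same Taylor series. \hfill$\blacksquare$

\section{Exceptional potentials and time dependent first integrals}

\subsection{The converse statement of Theorem \ref{main}}
For the linear equation, the energy of the mode $0$ is a quadratic first integral which is not a linear combination of $H$ and $P$. For the equations (\ref{list}) we recall the classical conservation laws \cite{DB,ZhS}. Set $g=V'(u)$ and $u_j=(\partial_t+\partial_x)^ju$. In the first two cases $g''=cg$, with $c=\mp\beta^2$, and we let
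\[
\varrho=u_2^2+\frac c4u_1^4,\qquad\varsigma=g'u_1^2 .
\]
In the third case $g''=\beta g'+2\beta^2g$, and we let
\[
\varrho=u_3^2+\frac53\beta u_2^3+5\beta^2u_1^2u_2^2+\frac13\beta^4u_1^6,\qquad
\varsigma=g'u_2^2+2g''u_1^2u_2+\beta^2(g'-\beta g)u_1^4 .
\]
Using $(\partial_t-\partial_x)u_1=-g$, one checks that $(\partial_t-\partial_x)\varrho+(\partial_t+\partial_x)\varsigma=0$. After eliminating the higher time derivatives by (\ref{kg}), $\int(\varrho+\varsigma)dx$ is thus an analytic first integral on $\mathcal H^s$, for $s\geq2$. On free waves its quadratic part grows like $k^4$ or $k^6$, whereas those of $H$ and $P$ grow like $k^2$. So its Taylor series is not a series in $H$ and $P$. \hfill$\blacksquare$

\subsection{Proof of Corollary \ref{time}}
Let $U_t$ be the flow of (\ref{kg}), so that $\cF_t=\cF_0\circ U_{-t}$ as germs at $0$. By Duhamel's formula, each Taylor coefficient of $\cF_t$ on Fourier modes is a finite combination of functions $t^je^{i\lambda t}$, with $\lambda$ real. By Cauchy's estimates it is bounded, so only $j=0$ occurs. The means
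\[
F_\lambda:=\lim_{T\to\infty}\frac1T\int_0^Te^{-i\lambda t}\cF_t\,dt
\]
exist coefficient by coefficient. They satisfy the same Cauchy estimates, so they are analytic near $0$, and $F_\lambda\circ U_t=e^{-i\lambda t}F_\lambda$. By Theorem \ref{main}, it suffices to show that $F_\lambda=0$ for $\lambda\neq0$.

Suppose that $F_\lambda\neq0$, and let $f$ be its homogeneous part of lowest degree. The function $|F_\lambda|^2$ is an analytic first integral. By Theorem \ref{main}, $f\bar f=\Phi(H_2,P)$, where $\Phi$ is a non zero polynomial and $H_2$ is the quadratic part of $H$. We restrict this identity to a large finite set of modes, including $0$, and we use complex coordinates $z_w$ which diagonalize the linear flow. Then $H_2$ and $P$ are linear in the products $z_wz_{\bar w}$.

Grade the polynomials by the differences between the exponents of $z_w$ and $z_{\bar w}$. The product $f\bar f$ is homogeneous for this grading, hence so is $f$. If its degree were not zero, some $z_w$ would divide $f$, and $\Phi(H_2,P)$ would vanish on $\{z_w=0\}$. This is impossible, because $H_2$ and the components of $P$ remain algebraically independent on this hyperplane. So $f$ is invariant under the linear flow, and $\lambda=0$. \hfill$\blacksquare$

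\appendix
\section{Appendix}

\subsection{Families of momenta with a given sum}
\begin{lemm}\label{irr}
If $r\geq4$ and $q\neq0$, then $\cV_r(q)$ is irreducible, and its projection to any $r-2$ factors is dominant.
\end{lemm}
\begin{proof}
Every component has dimension at least $rn-n-1$. Project to $(p_3,\dots,p_r)$ and let $q'=q-p_3-\dots-p_r$. The fibre is $\{p\in\Sigma\,|\ 2p\cdot q'=q'^2\}$. It has dimension at most $n-1$ if $q'\neq0$, and dimension $n$ otherwise. The set $\{q'=0\}$ has codimension at least $2$ in $\Sigma^{r-2}$. For $n\geq2$, this is because $p_r$ is determined there by the other momenta. For $n=1$, use the coordinates $p_i^+\in\C^*$, and note that $q'^-$ does not vanish identically on the hyperplane $q'^+=0$: it has a pole there, unless $r=4$ and $q^+=0$, in which case it equals $q^-\neq0$.

So the preimage of a proper subvariety has dimension at most $rn-n-2$, and every component dominates $\Sigma^{r-2}$. If $n\geq2$, the fibres over $\{q'^2\neq0,4\}$ are smooth connected quadrics, and the lemma follows. If $n=1$, then $p_1^+$ and $p_2^+$ are the roots of $X^2-q'^+X+q'^+/q'^-$. The discriminant has a simple zero along $q'^+=0$, so this double covering is irreducible.
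\end{proof}

\subsection{Subfamilies of a family of pairs}
\begin{lemm}\label{roots}
Let $r\geq3$, let $\vec k_1,\dots,\vec k_r\in\R^n$ vary with a fixed sum, and let $\Pi=\Pi(\vec k_1,\dots,\vec k_r)$. Let $S\subset\Pi$ and $p=p_S+q$, where $q\in\R^{1+n}$ is constant. Assume that $p^0+\omega(\vec p)$ or $p^0-\omega(\vec p)$ is a constant $c$. Then one of the following holds: $S=\emptyset$; $S=\Pi$; $S=\{p'\}$ and $p=p'+(c,\vec0)$; $S=\Pi-p'$ and $p=-p'+(c,\vec0)$.
\end{lemm}
\begin{proof}
Let $m_i\in\{0,1,2\}$ be the number of elements of $S$ in the $i$-th pair. Then $\vec p=\vec q+\sum m_i\vec k_i$, and $\omega(\vec k_i)$ occurs in $p^0$ exactly when $m_i=1$. The polynomials $1+|\vec k_i|^2$ are square free and pairwise non proportional, and $1+|\vec p|^2$ is constant or square free. Square roots of such polynomials are linearly independent over the rational functions, unless two of the polynomials are proportional.

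If $\vec p$ is constant, then all $m_i$ are equal and none is $1$, so $S=\emptyset$ or $S=\Pi$. Otherwise exactly one $m_i$ equals $1$, and $1+|\vec p|^2$ is proportional to $1+|\vec k_i|^2$. This forces $\vec p=\pm\vec k_i$, so the other $m_j$ are all equal to $0$ or all equal to $2$. These are the last two cases.
\end{proof}

\subsection{An arithmetic lemma}
\begin{lemm}\label{arith}
Fix $a\in\Lambda\setminus\{0\}$, $c\in\Lambda$ and a compact interval $I\subset(1,\infty)$, and set $\omega_k=\sqrt{1+(\xi^2-1)|k|^2/|a|^2}$. Let $\nu$ be a fixed sum of terms $\pm\omega_k$, $k\neq0$, and let $g(j,\xi)$ be either $j\xi+\nu\pm\omega_{ja+c}$ or $2\omega_{ja+c}$. For $\ell$ prime, there are $O(\ell^{2/3})$ integers $h$ prime to $\ell$, with $h/\ell\in I$, such that $g(j,h/\ell)\in\Z$ for some integer $|j|\leq2\ell$ for which $g(j,\cdot)$ is not constant.
\end{lemm}
\begin{proof}
By analyticity, the values $|j|\leq j_0$ contribute $O(1)$, for any fixed $j_0$. Let $R(j,y,\xi)$ be the product of the expressions $y-g(j,\xi)$ over all choices of signs of the square roots. It is a real polynomial. For $j$ large and $\xi\to\infty$, each factor has the form $\xi\lambda(j)+y+O(1/\xi)$, with $\lambda$ analytic. So the leading coefficient of $R$ in $\xi$ is $y^mR_0(j)$, where $R_0$ is a non zero polynomial and $m$ is the number of factors with $\lambda\equiv0$. For the second kind of $g$ we have $m=0$.

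Apply to the coefficients of $R$ a $\mathbb Q$-linear map $\R\to\mathbb Q$ which does not annihilate $R_0$, and clear the denominators. We get an integer polynomial which vanishes at all rational zeros of $R$, with leading coefficient $y^mR_1(j)$, $R_1\neq0$. So, if $g(j,h/\ell)=y\in\Z$, then $\ell$ divides $y^mR_1(j)$. We now use Jarn\'{\i}k's theorem \cite{J}: a strictly convex arc of length $O(\ell)$ contains $O(\ell^{2/3})$ integer points.

For $|j|>j_0$ of a given sign we have $g=j\chi(\xi)+\chi_1(1/j,\xi)$, with $\chi_1$ analytic. Here $\chi=\xi\pm\sqrt{\xi^2-1}$ for the first kind and $\chi=\pm2\sqrt{\xi^2-1}$ for the second. In all cases $\chi''\neq0$. So, if $j_0$ is large, the graph of $h\mapsto g(j,h/\ell)$ is strictly convex or concave, and has length $O(\ell)$. For large $\ell$, only $O(1)$ values of $j$ satisfy $\ell\,|\,R_1(j)$, and they contribute $O(\ell^{2/3})$.

There remains the case where $g$ is of the first kind and $y=\ell y'$, with $y'\in\Z$. As $|y|$ is comparable to $|j|$, the integer $y'$ is non zero and bounded, and $|j|$ is comparable to $\ell$. By the implicit function theorem, the equation $g(j,\xi)=\ell y'$ defines $j/\ell$ as a function of $\xi\in I$, which tends to $y'/\chi$ in $\mathcal C^2$ as $\ell\to\infty$. Since $1/\chi=\xi\mp\sqrt{\xi^2-1}$ has a non vanishing second derivative, the points $(h,j)$ lie on $O(1)$ strictly convex or concave arcs of length $O(\ell)$.
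\end{proof}

\begin{thebibliography}{99}
\bibitem{BZ} J. Baez, Z. Zhou, \emph{Scattering and complete integrability in the massive $\varphi^4$ theory}, J. Funct. Anal. 94 (1990).
\bibitem{BG} D. Bambusi, B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006).
\bibitem{B} G. Borg, \emph{Eine Umkehrung der Sturm--Liouvilleschen Eigenwertaufgabe}, Acta Math. 78 (1946).
\bibitem{Br} L. S. Brown, \emph{Summing tree graphs at threshold}, Phys. Rev. D 46 (1992).
\bibitem{C} O. Christov, \emph{Near-integrability of periodic Klein--Gordon lattices}, arXiv:1902.03903.
\bibitem{CMOR} P. A. Clarkson, J. B. McLeod, P. J. Olver, A. Ramani, \emph{Integrability of Klein--Gordon equations}, SIAM J. Math. Anal. 17 (1986).
\bibitem{DB} R. K. Dodd, R. K. Bullough, \emph{Polynomial conserved densities for the sine-Gordon equations}, Proc. Roy. Soc. London A 352 (1977).
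\bibitem{D} P. Dorey, \emph{Exact S-matrices}, arXiv:hep-th/9810026.
\bibitem{EH} P. M. Eakin, G. A. Harris, \emph{When $\Phi(f)$ convergent implies $f$ is convergent}, Math. Ann. 229 (1977).
\bibitem{G} B. Gabai, D. Maz\'a\v c, A. Shieber, P. Vieira, Y. Zhou, \emph{No particle production in two dimensions: recursion relations and multi-Regge limit}, J. High Energy Phys. (2019), arXiv:1803.03578.
\bibitem{HH} D. Harrivel, F. H\'elein, \emph{First integrals for non linear hyperbolic equations}, arXiv preprint, April 2007.
\bibitem{H} F. H\'elein, \emph{First integrals for nonlinear dispersive equations}, arXiv:1311.0722.
\bibitem{J} V. Jarn\'{\i}k, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. 24 (1926).
\bibitem{MW} W. Magnus, S. Winkler, \emph{Hill's equation}, Interscience, 1966.
\bibitem{MRS} J. J. Morales-Ruiz, J.-P. Ramis, C. Sim\'o, \emph{Integrability of Hamiltonian systems and differential Galois groups of higher variational equations}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
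\bibitem{PM} R. P\'erez-Marco, \emph{Convergence or generic divergence of the Birkhoff normal form}, Ann. of Math. 157 (2003).
\bibitem{Poi} H. Poincar\'e, \emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, tome I, chapitre V, Gauthier-Villars, 1892.
\bibitem{S} C. L. Siegel, \emph{On the integrals of canonical systems}, Ann. of Math. 42 (1941).
\bibitem{ZS} V. E. Zakharov, E. I. Schulman, \emph{On additional motion invariants of classical Hamiltonian wave systems}, Physica D 29 (1988), 283--320.
\bibitem{ZhS} A. V. Zhiber, A. B. Shabat, \emph{Klein--Gordon equations with a nontrivial group}, Soviet Phys. Dokl. 24 (1979).
\end{thebibliography}

\end{document}
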